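\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bit}[1]{\textbf{\textit{#1}}}
\newcommand{\cC}{\mathcal C}
\newcommand{\MSPL}{\mathsf{MSPL}}
\newcommand{\PL}{\mathsf{PL}}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\w}{\widetilde}

\begin{document}

\title{A Pontryagin--Thom theorem for curves on a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We identify the classifying space of oriented piecewise linear bordism with a complex of curve systems on a surface, in the limit of large genus. The same method shows that every closed orientable manifold of dimension at least $3$ admits a multisection.
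\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Ayala and Francis~\cite{AF} present the space of compactly-supported maps from a manifold to a Thom space as a Kan complex of the kind introduced by Quinn~\cite{Qu}, in which a $p$-simplex is a manifold with corners over $\Delta^p$. In the stable limit these complexes are the spaces of Thom spectra, and they have piecewise linear (PL) counterparts~\cite{BRS}. For example, the space $\Omega^{\infty+3}\MSPL$, whose $j^{th}$ homotopy group is the oriented bordism group $\Omega^{\PL}_{j+3}$, has closed $3$-manifolds as vertices, $4$-dimensional cobordisms as edges, and so on. Such a model contains all manifolds of all large dimensions, so it is no simpler than the objects it classifies.

\begin{itemize}
\item[] {\bf Question.} {\it Can a bordism space be built from manifolds so simple that each simplex is determined by finitely many curves on a surface?}
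\end{itemize}

We show that it can. A \bit{1-handlebody} is an orientable manifold obtained from a ball by attaching $1$-handles. Let $\Sigma_g$ be a closed oriented surface of genus $g$. Its \bit{multisection complex} $\cC_g$ is the following simplicial complex.
\begin{itemize}
\item A vertex is a $3$-dimensional $1$-handlebody with boundary $\Sigma_g$, up to homeomorphism fixing the boundary. Equivalently, it is a cut system ($g$ disjoint simple closed curves with connected complement) up to isotopy and handle slides.
\item Two vertices span an edge if the union of their handlebodies is a connected sum of copies of $S^1\times S^2$. This union is then filled with a $4$-dimensional $1$-handlebody.
\item Suppose that all proper subsets of a set of $p+1$ vertices span simplices, and have been filled. The fillings glue to a closed $(p+2)$-manifold. The set spans a simplex if this manifold is a connected sum of copies of $S^1\times S^{p+1}$. It is then filled with a $(p+3)$-dimensional $1$-handlebody.
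\end{itemize}
The empty connected sum is allowed, and all fillings are unique (Fact~\ref{LP}). Adding a handle to the surface, and one fixed curve on that handle to every cut system, defines a simplicial map $s\colon \cC_g\to\cC_{g+1}$. Let $\cC_\infty$ be the mapping telescope. A simplicial map $f$ from a PL $j$-sphere to $\cC_g$ determines a closed oriented $(j+3)$-manifold $M(f)$, the union of the fillings over the simplices of the sphere.

\begin{theorem}[Pontryagin--Thom for curves]\label{main}
There is a homotopy equivalence
\[
\cC_\infty~\simeq~\Omega^{\infty+3}\MSPL
\]
which, on $\pi_j$ for $j\geq 1$, carries the class of $f$ to the bordism class of $M(f)$.
\end{theorem}

When the sphere is the boundary of a simplex, $M(f)$ comes with a \bit{multisection} in the sense of Ben Aribi--Courte--Golla--Moussard~\cite{BCGM}. For a closed $d$-manifold $W$, this is a decomposition into $d-1$ manifolds with corners,
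\[
W=W_1\cup\dots\cup W_{d-1}~,
\]
whose common intersection is a closed connected surface, and in which any $k<d-1$ of the pieces intersect in a $1$-handlebody of dimension $d-k+1$. Multisections are Heegaard splittings for $d=3$ and trisections for $d=4$. Their existence was known for $d\leq 5$. We prove it in every dimension.

\begin{theorem}[Existence of multisections]\label{exist}
Every closed connected oriented PL manifold $W$ of dimension $d\geq 3$ admits a multisection. If $W$ has a PL triangulation with $t$ top-dimensional simplices, the genus of the surface can be taken to be at most $c_d\,t$, where $c_d$ depends only on $d$.
\end{theorem}

In particular, every such $W$ is determined up to PL homeomorphism by $d-1$ cut systems on one surface. The theorem also holds for smooth manifolds (Corollary~\ref{smooth}), and submanifolds of codimension at least $2$ can be put in bridge position (Corollary~\ref{bridge}).

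Both theorems come from one operation on simplicial complexes with colored vertices.

In {\bf \S\ref{sec.color}}, we prove a thinning theorem (Theorem~\ref{thin}). A coloring cuts a complex into strata, one for each set $I$ of colors. We remove a high-dimensional cell of the $I$-stratum by a stellar subdivision, and then recolor the cone on its link using only colors outside $I$. That recoloring is an instance of the same problem with fewer colors, so we can induct.

In {\bf \S\ref{sec.multi}}, we deduce Theorem~\ref{exist}. This gives surjectivity on homotopy groups in Theorem~\ref{main}.

In {\bf \S\ref{sec.light}}, we apply the operation over an arbitrary finite complex of parameters. Its intermediate stages do not consist of handlebodies, but every stratum of its trace is built by attaching only $0$- and $1$-handles.

In {\bf \S\ref{sec.PT}}, we show that a trace with this property gives a homotopy in $\cC_\infty$. This gives injectivity.

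\begin{remark}
Theorem~\ref{main} is stable in the genus, and we prove no connectivity estimate for $\cC_g\to\cC_\infty$. We also do not prove that two multisections of one manifold have a common stabilization, which is known for $d=3,4$. The appearance of $\MSPL$ in place of $\mathsf{MSO}$ reflects the fact that a diffeomorphism of the boundary of a ball need not extend smoothly, so curve systems do not determine smooth structures in high dimensions.
\end{remark}

\subsection{Bordism groups from curve systems}

Taking homotopy groups gives a description of bordism in the form of the classical Pontryagin--Thom theorem.

\begin{cor}
Let $j\geq1$. Every class in $\Omega^{\PL}_{j+3}$ is represented by $M(f)$ for some $g$ and some simplicial map $f\colon\partial\Delta^{j+1}\to\cC_g$. For any simplicial map $f$ from a PL $j$-sphere to $\cC_g$, the manifold $M(f)$ bounds if and only if $s^kf$ is null-homotopic for some $k$. In particular, $\cC_\infty$ is connected, and
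\[
\pi_1\cC_\infty\cong\ZZ~,\qquad \pi_2\cC_\infty\cong\ZZ/2~,\qquad \pi_3\cC_\infty=\pi_4\cC_\infty=0~,
\]
where the first isomorphism is the signature.
\end{cor}

\begin{proof}
Every bordism class has a connected representative, so the first statement follows from Theorem~\ref{exist}. The others follow from Theorem~\ref{main}, because PL and smooth oriented bordism agree through dimension $7$.
\end{proof}

\subsection{Comparison to preceding works}

The complexes of~\cite{Qu}, \cite{BRS} and~\cite{AF} allow arbitrary manifolds as simplices. We use the mock bundles of~\cite{BRS} to map $\cC_\infty$ to the PL version. The content of Theorem~\ref{main} is that restricting to $1$-handlebodies loses nothing.

Trisections were introduced, and shown to exist, by Gay--Kirby~\cite{GK}. The authors of~\cite{BCGM} define multisections, show that the cut systems determine the PL manifold, and prove existence in dimension $5$, leaving higher dimensions open. Moussard~\cite{Mo} constructs multisections of certain fiber bundles. We know of no earlier existence theorem for general manifolds of dimension $d\geq6$.

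Decomposing a manifold by a simplicial map to a simplex is the method of Rubinstein--Tillmann~\cite{RT}. Their decompositions exist in all dimensions, but the central submanifold has dimension about $d/2$, and the intersections of pieces need not be $1$-handlebodies. In dimension $4$, Bell--Hass--Rubinstein--Tillmann~\cite{BHRT} use bistellar flips to make the intersections collapse to graphs, and our moves generalize that use of flips. The recursive choice of fillings, and the control of traces, are the new ingredients here. Bridge position for surfaces in $4$-manifolds is due to Meier--Zupan~\cite{MZ}.

The low-dimensional part of $\cC_g$ is related to the cut system complex of Hatcher--Thurston~\cite{HT}. The use of loops of curve systems to describe $4$-manifolds appears in Kirby--Thompson~\cite{KT}, and Islambouli--Klug~\cite{IK} relate such loops in the pants complex to $4$-dimensional bordism. These works are the antecedents of the case $j=1$ of Theorem~\ref{main}.

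\subsection*{Terminology}
\begin{itemize}
\item Manifolds are compact and PL unless stated otherwise, and triangulations are PL. The symbol $\searrow$ denotes a polyhedral collapse. Our reference is~\cite{RS}.
\item A simplex $\sigma$ is identified with its set of vertices, whose cardinality is $|\sigma|$. Every simplicial complex contains the empty simplex. The join is denoted $\ast$, and $\Delta^S$ is the geometric simplex on a set $S$.
\item A pair of compact polyhedra $(P,P_0)$ is \bit{$m$-thin} if $P\searrow P_0\cup\Gamma$ for a subpolyhedron $\Gamma$ of dimension at most $m$. The elementary properties of this notion are collected in \S\ref{sec.app} and used throughout. In particular, an orientable manifold $P$ of dimension at least $2$ is a disjoint union of $1$-handlebodies if and only if $(P,\emptyset)$ is $1$-thin.
\end{itemize}

\section{Thinning colored complexes}\label{sec.color}

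Throughout this section, we fix an integer $m\geq0$ and a set $U$ of $n\geq1$ colors, and \emph{thin} means $m$-thin. Only the case $m=1$ is used later.

\subsection{Strata and fibers}

\begin{definition}
A \bit{colored complex} is a finite simplicial complex $K$ with a function $c$ from its vertices to $U$. Adjacent vertices may have the same color. The coloring defines a simplicial map $K\to\Delta^U$, whose barycentric coordinates we denote $t_i$. For $\emptyset\neq I\subset U$, the \bit{$I$-stratum} is
\[
K_I:=\Bigl\{x\in K\mid t_i(x)=\max_{j\in U}t_j(x)\text{ for all }i\in I\Bigr\}~,
\]
and the \bit{$I$-fiber} $Q_I(K)\subset K_I$ is the preimage of the barycenter of $\Delta^I$. By convention, $Q_\emptyset$ is a point.
\end{definition}

\begin{observation}\label{cells}
The fiber $Q_I(K)$ has one convex cell for each simplex $\sigma$ with $c(\sigma)=I$, namely
\[
Q_I(\sigma)\cong\prod_{i\in I}\Delta^{\sigma\cap c^{-1}(i)}~,\qquad \dim Q_I(\sigma)=|\sigma|-|I|~.
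\]
If $\rho$ and $\beta$ have disjoint color sets, the cell of $\rho\ast\beta$ is the product of the cells of $\rho$ and $\beta$.
\end{observation}

\begin{lemma}\label{fiber}
Let $K^0\subset K$ be a subcomplex. Then $K_I\searrow K^0_I\cup Q_I(K)$. Consequently, if $(Q_I(K),Q_I(K^0))$ is thin, then so is $(K_I,K^0_I)$.
\end{lemma}

\begin{proof}
Let $\sigma$ be a simplex with $c(\sigma)\supsetneq I$, and consider the convex polytope $P=\sigma\cap K_I$. Choose an interior point $x$ of $\sigma$ over the barycenter of $\Delta^{c(\sigma)}$. Then $x\in\partial P$. A facet of $P$ either lies in $\partial\sigma$, and misses $x$, or is cut out by an equation $t_j=t_i$ with $i\in I$ and $j\in c(\sigma)\smallsetminus I$, and contains $x$. So $P\cap\partial\sigma$ is the union of the facets that miss $x$. This union is a ball, and $P$ is the cone on it. Hence $P\searrow P\cap\partial\sigma$.

Perform these collapses for all such $\sigma\notin K^0$, in order of decreasing dimension. A simplex with $c(\sigma)\not\supset I$ misses $K_I$, and one with $c(\sigma)=I$ meets $K_I$ in $Q_I(\sigma)$. So what remains is $K_I^0\cup Q_I(K)$.
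\end{proof}

The strata are the preimages of the dual cells of $\Delta^U$, so the following is an instance of~\cite{Co}.

\begin{fact}\label{cohen}
If $K$ triangulates a $d$-manifold, then $K_I$ is a manifold of dimension $d-|I|+1$, with boundary $(\partial K)_I\cup\bigcup_{j\notin I}K_{I\cup\{j\}}$. An orientation of $K$ and an ordering of $U$ orient all strata compatibly.
\end{fact}

\subsection{Moves}

\begin{definition}\label{move}
Let $\sigma$ be a simplex of a colored complex $K$, with color set $I\neq\emptyset,U$. Suppose that its link $\Lambda$ has no vertex with color in $I$. A \bit{filling} of $\Lambda$ is a linear subdivision $B$ of the cone on $\Lambda$ that does not subdivide $\Lambda$, with an extension of the coloring of $\Lambda$ taking values in $U\smallsetminus I$, such that
\[
\bigl(Q_J(B),Q_J(\Lambda)\bigr)\text{ is thin for every }\emptyset\neq J\subset U\smallsetminus I~.
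\]
The \bit{move} at $\sigma$ replaces the star $\sigma\ast\Lambda$ by $\partial\sigma\ast B$. The result $K'$ is a subdivision of $K$. Both $K$ and $K'$ are subcomplexes of
\[
K^+:=K\cup_{\sigma\ast\Lambda}(\sigma\ast B)~.
\]
\end{definition}

\begin{lemma}\label{effect}
In this situation, let $\emptyset\neq L\subset U$.
\begin{enumerate}
\item The pair $(Q_L(K^+),Q_L(K))$ is thin.
\item If $L\not\supset I$, then $Q_L(K')=Q_L(K^+)$.
\item The simplices of $K'$ with color set $I$ are those of $K$, except for $\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
The simplices of $K^+$ not in $K$ are the joins $\rho\ast\beta$, where $\rho\subset\sigma$ may be empty and $\beta$ is a simplex of $B$ not in $\Lambda$. Here $c(\rho)\subset I$, while $c(\beta)$ is nonempty and disjoint from $I$. Put $J=L\smallsetminus I$. If $J=\emptyset$, none of these simplices has color set $L$. Otherwise, Observation~\ref{cells} gives
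\[
Q_L(K^+)=Q_L(K)\underset{A\times Q_J(\Lambda)}{\cup}\bigl(A\times Q_J(B)\bigr)~,\qquad A:=Q_{L\cap I}(\sigma)~.
\]
The polytope $A$ is convex and nonempty, so Lemma~\ref{basic} proves (1).

The simplices of $K^+$ not in $K'$ are those that contain $\sigma$. Their color sets contain $I$, which proves (2). The only one whose color set equals $I$ is $\sigma$. We have seen that no new simplex has color set $I$, so (3) follows.
\end{proof}

\begin{lemma}\label{trace}
Suppose that $K$ triangulates a manifold, and that $K^\ast$ is obtained from $K$ by moves at simplices not in $\partial K$. Then there is a colored triangulated cobordism $T$ from $K$ to $K^\ast$, which is a product along $\partial K$, such that $(T_L,K_L)$ is thin for every $\emptyset\neq L\subset U$.
\end{lemma}

\begin{proof}
Begin with $K\times[0,1]$, triangulated without new vertices and colored through the projection to $K$. Its fibers are the products $Q_L(K)\times[0,1]$. For each move in turn, attach $\sigma\ast B$ to the current outgoing boundary along $\sigma\ast\Lambda$. Since $\Lambda$ is a sphere and $B$ is a ball, this attaches a ball along a ball in its boundary. Every added simplex has a new vertex, so the result is a simplicial complex. The fibers change as in Lemma~\ref{effect}(1). Thus $(Q_L(T),Q_L(K))$ is thin, and Lemma~\ref{fiber} applies.
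\end{proof}

Note that Lemma~\ref{trace} includes the strata with $L\supset I$, about which Lemma~\ref{effect}(2) says nothing.

\subsection{The thinning theorem}

\begin{theorem}\label{thin}
Let $K$ be a colored complex with $\dim K\leq n-1+2m$, and let $K^0\subset K$ be a subcomplex.
\begin{enumerate}
\item Let $I$ be a nonempty proper subset of $U$. Finitely many moves, at simplices outside $K^0$ with color set $I$, make the pair $(Q_I(K),Q_I(K^0))$ thin.
\item Finitely many moves at simplices outside $K^0$ make these pairs thin for all nonempty proper $I\subset U$ simultaneously.
\end{enumerate}
\end{theorem}

\begin{proof}
Moves outside $K^0$ change neither $K^0$ nor $\dim K$. We induct on $n$. For $n=1$ there is nothing to prove.

We first prove (1). Call a simplex $\sigma\notin K^0$ \emph{bad} if $c(\sigma)=I$ and $|\sigma|\geq|I|+m+1$. If there are no bad simplices, all cells of $Q_I(K)$ outside $Q_I(K^0)$ have dimension at most $m$, and we are done. Otherwise, choose a bad simplex $\sigma$ of largest dimension. Its link $\Lambda$ has no vertex with color in $I$, since adding such a vertex to $\sigma$ would give a larger bad simplex.

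Put $r=n-|I|$, so that $1\leq r<n$. Give the apex of the cone on $\Lambda$ any color in $U\smallsetminus I$. This cone is colored by $r$ colors, and its dimension is at most
\begin{equation}\label{count}
\dim K-|\sigma|+1~\leq~(n-1+2m)-(|I|+m+1)+1~=~r-1+m~.
\end{equation}
By induction, statement (2) applies to the cone and its subcomplex $\Lambda$. It produces a subdivision $B$ such that $(Q_J(B),Q_J(\Lambda))$ is thin for every nonempty proper $J\subset U\smallsetminus I$. For $J=U\smallsetminus I$, Observation~\ref{cells} and~(\ref{count}) give $\dim Q_J(B)\leq m$, so that pair is thin too. Therefore $B$ is a filling. By Lemma~\ref{effect}(3), the resulting move lowers the number of bad simplices by one. Repeating proves (1).

To prove (2), apply (1) to the nonempty proper subsets of $U$ in order of increasing cardinality. Suppose that $L$ is treated before $I$. Then $L\not\supset I$. By Lemma~\ref{effect}(1) and (2), each move with color set $I$ enlarges $Q_L$ by a thin pair. So the pair $(Q_L(K),Q_L(K^0))$ stays thin.
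\end{proof}

\begin{observation}\label{size}
This procedure multiplies the number of maximal simplices by at most a constant depending on $n$ and $m$. Indeed, group the moves into rounds according to the color set and the dimension of $\sigma$. The number of rounds is bounded in terms of $n$ and $m$. Two simplices moved in the same round lie in no common simplex, by maximality, and neither move changes the star of the other. By induction on $n$, the number of maximal simplices in a filling is at most a constant times the number in the link. So each round costs a bounded factor.
\end{observation}

\section{Multisections}\label{sec.multi}

From now on, \emph{thin} means $1$-thin.

\subsection{Families}

\begin{definition}
A \bit{family} $N$ over a simplicial complex $X$ consists of oriented manifolds $N_\tau$ of dimension $|\tau|+2$, one for each simplex $\tau\in X$ including $\tau=\emptyset$, such that
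\[
N_\tau\cap N_\rho=N_{\tau\cap\rho}\qquad\text{and}\qquad \partial N_\tau=\bigcup_{\rho\subsetneq\tau}N_\rho~.
\]
We order the vertices of $X$ and require the orientations to be compatible, with the usual incidence signs. The closed surface $N_\emptyset$ is the \bit{central surface}. We call $N$ a \bit{handlebody family} if $N_\emptyset$ is connected and every other $N_\tau$ is a $1$-handlebody.
\end{definition}

In the language of~\cite[Chapter II]{BRS}, a family is an oriented mock bundle over the cone on $X$ whose blocks over $X$ are empty. The orientations in a handlebody family are determined by that of the central surface, so the ordering of $X$ is immaterial for such families. A multisection of a $d$-manifold $W$ is a handlebody family over $\partial\Delta^{\{1,\dots,d-1\}}$ with union $W$; the piece $W_i$ lies over the facet opposite to $i$.

We use the standard collaring theorem for the faces of a mock bundle, in the following form. A family is isomorphic to the family obtained from it by adding external collars,
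\begin{equation}\label{collar}
N_\tau~\cong~\bigcup_{\rho\subset\tau}N_\rho\times[0,1]^{\tau\smallsetminus\rho}~.
\end{equation}
In particular, the faces $N_\rho\subset N_\tau$ have product neighborhoods $N_\rho\times[0,1]^{\tau\smallsetminus\rho}$ that are compatible with passing to faces.

\begin{lemma}\label{conn}
Let $N$ be a family in which $N_\tau$ is a disjoint union of $1$-handlebodies for every $\tau\neq\emptyset$. Then each component of each $N_\tau$ contains exactly one component of the central surface. If the central surface is connected, or if $\bigcup_\tau N_\tau$ is connected, then $N$ is a handlebody family.
\end{lemma}

\begin{proof}
Induct on $|\tau|$. For $\tau\neq\emptyset$, a component of $N_\tau$ is a $1$-handlebody of dimension at least $3$, so its boundary is nonempty and connected. This boundary is a union of components of smaller faces, each of which contains exactly one component of $N_\emptyset$. If two of them meet, they share a component of a common face, and so contain the same component of $N_\emptyset$. This proves the first claim. The same argument shows that $N_\emptyset$ is connected if $\bigcup_\tau N_\tau$ is, and the second claim follows.
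\end{proof}

\subsection{Existence}

\begin{proof}[Proof of Theorem~\ref{exist}]
Let $U=\{1,\dots,n\}$ with $n=d-1$. Triangulate $W$, and color the vertices arbitrarily. Since $d=n-1+2$, Theorem~\ref{thin}(2) applies with $m=1$ and with $K^0$ empty. Let $K$ be the resulting subdivision. By Fact~\ref{cohen}, the strata
\[
N_\rho:=K_{U\smallsetminus\rho}~,\qquad \rho\subsetneq U~,
\]
form a family over $\partial\Delta^U$ with union $W$. By Lemma~\ref{fiber}, $N_\rho$ is a disjoint union of $1$-handlebodies for $\rho\neq\emptyset$. Since $W$ is connected, Lemma~\ref{conn} shows that $N$ is a multisection.

The central surface $Q_U(K)$ has at most one $2$-cell for each $d$-simplex of $K$, and each such cell is a triangle or a square. The bound on the genus therefore follows from Observation~\ref{size}.
\end{proof}

\begin{cor}\label{smooth}
Every closed connected oriented smooth manifold $W$ of dimension $d\geq3$ has a multisection by smooth submanifolds with corners. After rounding corners, the intersections of fewer than $d-1$ pieces are diffeomorphic to $1$-handlebodies.
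\end{cor}

\begin{proof}
Apply Theorem~\ref{exist} to a smooth triangulation. By~(\ref{collar}), the interiors of the strata have compatible PL product neighborhoods $\mathsf{int}(N_\rho)\times\RR^{d-2-|\rho|}$, in which the pieces are products of $\mathsf{int}(N_\rho)$ with the cones of a linear fan. The product structure theorem~\cite[Part I]{HM} says that a smoothing of $P\times\RR^k$ is isotopic to a product smoothing, relative to a neighborhood of a closed subset of $P$ over which it already is one. Apply it to the strata in order of increasing dimension. After the resulting isotopy, all strata are smooth submanifolds with corners. Finally, a PL $1$-handlebody has a unique smoothing up to isotopy, since it is homotopy equivalent to a graph and $\PL/\mathsf O$ is simply connected~\cite{HM}.
\end{proof}

\begin{cor}\label{bridge}
In Theorem~\ref{exist}, let $Z\subset W$ be a closed locally flat submanifold of codimension at least $2$. The multisection can be chosen so that $Z$ meets the central surface in a finite set, and so that every other stratum has a decomposition into $0$- and $1$-handles in which its intersection with $Z$ consists of unknotted disks in distinct $0$-handles.
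\end{cor}

\begin{proof}
Triangulate the pair $(W,Z)$ and subdivide barycentrically. Give the barycenter of each $k$-simplex of $Z$ the color $k+1$, which is at most $d-1$, and color the other vertices arbitrarily. No simplex of $Z$ now has a repeated color, so each $Q_I(Z)$ is finite. Apply Theorem~\ref{thin}(2) with $K^0=Z$. For $I\neq U$, the fiber $Q_I(K)$ lies in the interior of $K_I$, and it collapses to a graph $\Gamma$ containing $Q_I(Z)$. So the strata again form a multisection. Lemma~\ref{fiber}, applied to $(K,Z)$ and then to $Z$, gives a collapse of pairs
\[
(K_I,Z_I)\searrow(\Gamma,Q_I(Z))~.
\]
The pair $(K_I,Z_I)$ is locally flat, because $(W,Z)$ is locally its product with a Euclidean space. It is therefore a regular neighborhood of $(\Gamma,Q_I(Z))$ in the sense of pairs~\cite[Chapter 4]{RS}. The handle decomposition of a second derived neighborhood has the stated form.
\end{proof}

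\section{Light cobordisms}\label{sec.light}

\begin{definition}
Let $N$ and $N'$ be families over $X$. A \bit{cobordism} $T$ from $N$ to $N'$ consists of compatibly oriented manifolds $T_\tau$ of dimension $|\tau|+3$, for $\tau\in X$, such that
\[
T_\tau\cap T_\rho=T_{\tau\cap\rho}\qquad\text{and}\qquad \partial T_\tau=N_\tau\cup N'_\tau\cup\bigcup_{\rho\subsetneq\tau}T_\rho~,
\]
where $N$ and $N'$ are disjoint, and $T_\tau$ meets them in $N_\tau$ and $N'_\tau$. The cobordism is \bit{light} if $(T_\tau,N_\tau)$ is thin for every $\tau$, including $\tau=\emptyset$.
\end{definition}

Light cobordisms compose, by Lemma~\ref{basic}. The following is the key result in this section.

\begin{theorem}\label{repair}
Every family over a finite complex $X$ with nonempty central surface admits a light cobordism to a handlebody family.
\end{theorem}

We prove it after two lemmas. A subcomplex $Y\subset X$ is \bit{full} if it contains every simplex of $X$ whose vertices it contains. We allow $Y=\{\emptyset\}$.

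\begin{lemma}\label{extend}
Let $N$ be a family over $X$, and let $Y\subset X$ be full. A cobordism $T$ from $N_{|Y}$ to a family $N'$ over $Y$ extends to a cobordism $\w T$ from $N$ to a family $\w N$ over $X$, with the following properties.
\begin{enumerate}
\item For each vertex $v\notin Y$, we have $\w N_v\cong N_v\cup T_\emptyset$.
\item If $T$ is light, then $\w T$ is light.
\item If $T$ is light, $\tau\notin Y$, and $N_\tau$ is a disjoint union of $1$-handlebodies, then so is $\w N_\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\tau\in X$, let $\rho$ be its largest face in $Y$. Put $D=[0,1]^{\tau\smallsetminus\rho}$, and let $N_\rho\times D\subset N_\tau$ be the product neighborhood given by~(\ref{collar}). Define
\[
\w T_\tau:=\bigl(N_\tau\times[0,1]\bigr)\underset{(N_\rho\times D)\times\{1\}}{\cup}\bigl(T_\rho\times D\bigr)~.
\]
The product neighborhoods are compatible with faces, so these manifolds form a cobordism over $X$. Over $Y$, it is $T$ with a collar added. Statement (2) follows from Lemma~\ref{basic}.

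Now let $\tau\notin Y$. Let $D'\subset D$ be the set of points with some coordinate equal to $1$. It is a ball in $\partial D$. The outgoing end of $\w T_\tau$ is
\[
\w N_\tau~=~\overline{N_\tau\smallsetminus(N_\rho\times D)}~\underset{N_\rho\times D'}{\cup}~(T_\rho\times D')~\underset{N'_\rho\times D'}{\cup}~(N'_\rho\times D)~.
\]
Taking $\tau$ to be a vertex gives (1). In general, the first term is homeomorphic to $N_\tau$, since it is the complement of a collar of a face. If $T$ is light, the second term is attached by a thin pair, because $D'$ is collapsible. The third term collapses to its attaching region. So $(\w N_\tau,\emptyset)$ is thin whenever $(N_\tau,\emptyset)$ is, which proves (3).
\end{proof}

\begin{lemma}\label{onesimplex}
Let $N$ be a family over the complex of faces of a nonempty simplex $\tau$. There is a light cobordism from $N$ to a family $N'$ such that $N'_\tau$ is a disjoint union of $1$-handlebodies.
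\end{lemma}

\begin{proof}
Take the set of colors $U=\tau\sqcup\{0\}$, and form the polyhedron
\[
K:=\bigcup_{\rho\subset\tau}N_\rho\times\Delta^{U\smallsetminus\rho}~\subset~N_\tau\times\Delta^U~.
\]
Triangulate $N_\tau$ with all its faces as subcomplexes, and give the products their staircase triangulations. The projection $K\to\Delta^U$ is then simplicial, so it colors $K$.

This polyhedron is a manifold of dimension $|\tau|+2=|U|+1$, with boundary $\{t_0=0\}$. Indeed, locally $N_\tau$ is $\RR^k\times\RR^S_{\geq0}$ for some $S\subset\tau$. The map $(u,x,t)\mapsto(u,(x_v-t_v)_{v\in S})$ identifies the part of $K$ over this chart with the product of $\RR^k$ and the convex set $\{y\in\RR^S\mid\sum_v\max(-y_v,0)\leq1\}$.

For $\rho\subset\tau$, the stratum $K_{U\smallsetminus\rho}$ is the union, over $\rho'\subset\rho$, of the products of $N_{\rho'}$ with the dual cell of $\Delta^{U\smallsetminus\rho}$ in $\Delta^{U\smallsetminus\rho'}$. This dual cell is a cube $[0,1]^{\rho\smallsetminus\rho'}$. By~(\ref{collar}), the strata $K_{U\smallsetminus\rho}$ therefore form a family isomorphic to $N$. They are disjoint from $\partial K$, which has no vertex of color $0$.

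Apply Theorem~\ref{thin}(1) with $m=1$, $I=\{0\}$ and $K^0=\partial K$. Let $K^\ast$ be the result, and let $\mathsf T$ be the colored cobordism of Lemma~\ref{trace}. Put
\[
N'_\rho:=K^\ast_{U\smallsetminus\rho}\qquad\text{and}\qquad T_\rho:=\mathsf T_{U\smallsetminus\rho}~.
\]
By Fact~\ref{cohen} and Lemma~\ref{trace}, $T$ is a light cobordism from $N$ to $N'$. By Lemma~\ref{fiber}, $N'_\tau=K^\ast_{\{0\}}$ is a disjoint union of $1$-handlebodies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{repair}]
Treat the nonempty simplices $\tau$ of $X$ in order of decreasing dimension. At each step, apply Lemma~\ref{onesimplex} to the current family over $\tau$, and extend the cobordism over $X$ by Lemma~\ref{extend}. No simplex treated earlier is a face of $\tau$. So, by Lemma~\ref{extend}(3), the manifolds over those simplices remain disjoint unions of $1$-handlebodies. At the end, this holds over every nonempty simplex.

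The resulting central surface $\Sigma'$ is nonempty, by Lemma~\ref{handles}(2). Attach oriented $1$-handles to $\Sigma'\times[0,1]$ so as to make its outgoing boundary connected, and apply Lemma~\ref{extend} once more, with $Y=\{\emptyset\}$. By Lemma~\ref{conn}, the result is a handlebody family.
\end{proof}

\section{The multisection complex}\label{sec.PT}

In this section, we prove Theorem~\ref{main}. We abbreviate $\mathsf B:=\Omega^{\infty+3}\MSPL$.

\subsection{Handlebody families as simplicial maps}

The following is due to Laudenbach--Po\'enaru~\cite{LP} in dimension $4$. For higher dimensions, see Cavicchioli--Hegenbarth~\cite{CH} and the account in~\cite{BCGM}.

\begin{fact}\label{LP}
Every PL homeomorphism between the boundaries of two $1$-handlebodies of dimension at least $4$ extends to a PL homeomorphism between the handlebodies.
\end{fact}

By definition, a finite set of vertices of $\cC_g$ spans a simplex exactly when there is a handlebody family over a simplex, with central surface $\Sigma_g$, having those vertices.

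\begin{lemma}\label{dict}
Restriction to vertices gives a bijection from handlebody families over $X$ with central surface $\Sigma_g$, up to isomorphism fixing $\Sigma_g$, to simplicial maps $X\to\cC_g$.
\end{lemma}

\begin{proof}
A handlebody family defines a simplicial map, by restriction to faces with distinct vertices. Two families that define the same map are isomorphic, by Fact~\ref{LP} and induction over skeleta.

For existence, first let $X$ be a simplex. If the map is injective, the family exists by the definition of $\cC_g$. So it suffices to repeat a vertex $v$ in a handlebody family $N$ over a simplex $\tau$. Choose a PL function $h\colon N_\tau\to[0,1]$ that is the collar coordinate near the face $N_{\tau\smallsetminus v}$ and is positive off that face. Form the pinched product
\[
\{(x,y)\in N_\tau\times[0,1]\mid y\leq h(x)\}~.
\]
Its faces $y=0$ and $y=h(x)$ are two copies of $N_\tau$ meeting along $N_{\tau\smallsetminus v}$. Together with its restrictions to the faces of $N_\tau$, it forms a family over $\tau$ with $v$ doubled. Each member collapses to a member of $N$, so this is a handlebody family. For general $X$, glue these families inductively, using the uniqueness already proved.
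\end{proof}

We write $N^f$ for the family corresponding to $f\colon X\to\cC_g$. Let $C_g$ be the cobordism from $\Sigma_g$ to $\Sigma_{g+1}$ obtained by attaching one $1$-handle to $\Sigma_g\times[0,1]$. The stabilization $s$ carries a handlebody $H$ to $H\cup C_g$. It is simplicial, because Lemma~\ref{extend} for $Y=\{\emptyset\}$ and $T_\emptyset=C_g$ carries $N^f$ to a handlebody family, namely $N^{sf}$.

\begin{lemma}\label{contig}
Let $f\colon X\to\cC_g$ be simplicial, and let $T$ be a light cobordism from $N^f$ to a handlebody family $N'$. Then, for some $k$, there is an identification $N'_\emptyset\cong\Sigma_{g+k}$ for which the map $f'\colon X\to\cC_{g+k}$ corresponding to $N'$ is homotopic to $s^kf$.
\end{lemma}

\begin{proof}
By Lemma~\ref{handles}(2), $T_\emptyset$ is obtained from $\Sigma_g\times[0,1]$ by attaching $0$- and $1$-handles. Each of its components meets the connected surface $N'_\emptyset$. So $T_\emptyset$ is connected, and the $0$-handles can be canceled. After sliding the feet of the remaining $1$-handles, we obtain a homeomorphism
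\[
T_\emptyset\cong C_g\cup\dots\cup C_{g+k-1}
\]
fixing $\Sigma_g$. This identifies $N'_\emptyset$ with $\Sigma_{g+k}$.

Let $\tau$ be a simplex of $X$, and let $\tau_0\sqcup\tau_1$ be the simplex spanned by two copies of its vertices. By Lemma~\ref{dict}, there is a handlebody family over $\tau_0\sqcup\tau_1$ that restricts to $N^f_{|\tau}$ on each copy. Apply Lemma~\ref{extend} to this family, with $Y$ the complex of faces of $\tau_1$ and with the cobordism $T_{|\tau}$. Over the faces of $\tau_1$, the new family is $N'$. Over every other face, it is a disjoint union of $1$-handlebodies, by Lemma~\ref{extend}(3). So it is a handlebody family, by Lemma~\ref{conn}. By Lemma~\ref{extend}(1), its vertices in $\tau_0$ are the $s^kf(v)$ for $v\in\tau$.

Hence $s^kf(\tau)\cup f'(\tau)$ spans a simplex of $\cC_{g+k}$. This holds for every $\tau$, so the straight-line homotopy joins $s^kf$ to $f'$.
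\end{proof}

\subsection{The comparison map}

We use the following results of~\cite[Chapter II]{BRS}.

\begin{fact}\label{mock}
\begin{enumerate}
\item[]
\item Families over $X$ with empty central surface are the oriented mock bundles over $X$ with $3$-dimensional fibers. Their cobordism classes are in natural bijection with $[X,\mathsf B]$.
\item For $X$ a PL $j$-sphere with $j\geq1$, the identification $[X,\mathsf B]=\pi_j\mathsf B\cong\Omega^{\PL}_{j+3}$ carries a mock bundle to the bordism class of the union of its blocks. Here $\mathsf B$ is a connected infinite loop space, since $\Omega^{\PL}_3=0$.
\item A mock bundle over a cell complex can be subdivided to a mock bundle over any subdivision of that complex, leaving the blocks over undivided cells unchanged.
\end{enumerate}
\end{fact}

Choose cobordisms $E_g$ from $\Sigma_g$ to the empty surface with $E_g=C_g\cup E_{g+1}$. To do so, begin with $E_0=D^3$, and inductively remove from $E_g$ a collar together with a $1$-handle.

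Let $N$ be a family over $X$ with central surface $\Sigma_g$. Lemma~\ref{extend}, for $Y=\{\emptyset\}$ and $T_\emptyset=E_g$, turns $N$ into a family with empty central surface. Its class in $[X,\mathsf B]$ is denoted $\omega(N)$. The identity map of $\cC_g$ thereby gives a map $\omega_g\colon\cC_g\to\mathsf B$.

For simplicial $f\colon X\to\cC_g$, we have
\[
\omega(N^f)=\omega_g\circ f~.
\]
Indeed, Lemma~\ref{dict} gives a family over the simplicial mapping cylinder of $f$ that restricts to $N^f$ at one end and to $N^{\mathsf{id}}$ at the other. Also $\omega(N^{sf})=\omega(N^f)$, by the choice of the $E_g$. Therefore $\omega_{g+1}\circ s\simeq\omega_g$, and the maps $\omega_g$ extend to a map
\[
\omega\colon\cC_\infty\longrightarrow\mathsf B~.
\]

\begin{observation}\label{value}
Let $S$ be a PL $j$-sphere with $j\geq1$, and let $f\colon S\to\cC_g$ be simplicial. Then $\omega\circ f$ represents the bordism class of $M(f)=\bigcup_\tau N^f_\tau$. Indeed, the members of the cobordism in Lemma~\ref{extend} glue to the manifold
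\[
\bigl(M(f)\times[0,1]\bigr)\cup\bigl(E_g\times D^{j+1}\bigr)~,
\]
which is a bordism from $M(f)$ to the union of the blocks of the mock bundle.
\end{observation}

\subsection{Proof of Theorem~\ref{main}}

Let $j\geq0$, let $S$ be a PL $j$-sphere, and let $f\colon S\to\cC_g$ be simplicial. Suppose that $M(f)$ is the boundary of an oriented manifold $W$. We claim that $s^kf$ is null-homotopic for some $k$.

Let $D$ be a ball with boundary $S$, regarded as a single cell. The family $N^f$ is a mock bundle over the cone on $S$. Extend it over the cone on $D$ by placing the empty block over $D$ and the block $W$ over the top cell. Subdivide $D$ as $X:=v\ast S$, and subdivide the cone on $D$ accordingly. By Fact~\ref{mock}(3), we obtain a family $N$ over $X$ whose restriction to $S$ is $N^f$.

Theorem~\ref{repair} gives a light cobordism $T$ from $N$ to a handlebody family $N'$ over $X$. Apply Lemma~\ref{contig} to the restriction of $T$ to $S$. It identifies $N'_\emptyset$ with $\Sigma_{g+k}$ for some $k$, so that $N'$ corresponds to a simplicial map $f'\colon X\to\cC_{g+k}$, and it shows that $s^kf\simeq f'_{|S}$. Since $X$ is a cone, $f'_{|S}$ is null-homotopic. This proves the claim.

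For $j=0$, the hypothesis of the claim always holds, because $\Omega^{\PL}_3=0$. So $\cC_\infty$ is connected.

Now let $j\geq1$. By compactness and simplicial approximation, every element of $\pi_j\cC_\infty$ is freely homotopic to a simplicial map $f$ from a PL $j$-sphere to some $\cC_g$. By Observation~\ref{value}, $\omega$ carries this element to the class of $M(f)$. The claim then shows that $\pi_j(\omega)$ has trivial kernel.

Finally, every class in $\Omega^{\PL}_{j+3}$ is represented by a connected manifold $M$. Theorem~\ref{exist} gives a multisection of $M$, which is a handlebody family over $\partial\Delta^{j+1}$. By Lemma~\ref{dict}, $M\cong M(f)$ for a simplicial map $f\colon\partial\Delta^{j+1}\to\cC_g$. Since $\cC_\infty$ is connected and $\mathsf B$ is a simple space, $\pi_j(\omega)$ is surjective.

Thus $\omega$ is a weak equivalence between spaces of the homotopy type of CW complexes, and so is a homotopy equivalence. \qed

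\section{Appendix: thin pairs}\label{sec.app}

This section records the elementary facts about collapses that are used above.

\begin{lemma}\label{basic}
Let $(P_1,P_0)$ be an $m$-thin pair.
\begin{enumerate}
\item If $R\cap P_1=P_0$, then $(R\cup P_1,R)$ is $m$-thin.
\item If $(P_2,P_1)$ is $m$-thin, then so is $(P_2,P_0)$.
\item If $A$ is collapsible, then $(A\times P_1,A\times P_0)$ is $m$-thin.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (1) is immediate from the definition.

For (2), write $P_2\searrow P_1\cup\Gamma$ and $P_1\searrow P_0\cup\Gamma'$, with $\Gamma$ and $\Gamma'$ of dimension at most $m$. Triangulate so that these polyhedra are subcomplexes and the second collapse is simplicial. Its elementary collapses can be reordered by decreasing dimension. Perform only those whose free face has dimension at least $m$. Such a face is not a proper face of any simplex of $\Gamma$, so these collapses are also valid in $P_1\cup\Gamma$, provided that we keep any $m$-simplices of $\Gamma$ in $P_1$ out of $\Gamma$. We arrange this by first replacing $\Gamma$ with the closure of $\Gamma\smallsetminus P_1$. The result is the union of $P_0$ with a polyhedron of dimension at most $m$.

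For (3), a collapse of $A$ to a point $a$ gives a collapse
\[
A\times P_1\searrow(A\times P_0)\cup(\{a\}\times P_1)~.
\]
Now apply (1).
\end{proof}

\begin{lemma}\label{handles}
\begin{enumerate}
\item[]
\item An orientable manifold $P$ of dimension at least $2$ is a disjoint union of $1$-handlebodies if and only if $(P,\emptyset)$ is $1$-thin.
\item Let $C$ be a $3$-dimensional cobordism starting at a closed surface $\Sigma$. The pair $(C,\Sigma)$ is $1$-thin if and only if $C$ is obtained from $\Sigma\times[0,1]$ by attaching $0$- and $1$-handles.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases, a handle decomposition gives a collapse to the cores of the handles. Conversely, suppose that $P\searrow\Gamma$, or that $C\searrow\Sigma\cup\Gamma$, for a graph $\Gamma$. After external collars are attached, the manifold is a neighborhood of this polyhedron and collapses to it. It is therefore a regular neighborhood~\cite[Chapter 3]{RS}. By uniqueness, it is homeomorphic to a second derived neighborhood, by a homeomorphism fixing the polyhedron. The second derived neighborhood has a $0$-handle for each vertex and a $1$-handle for each edge of $\Gamma$ outside $\Sigma$. In case (2), all these handles lie on the side of $\Sigma$ that contains $C$.
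\end{proof}

\begin{thebibliography}{BCGM}

\bibitem[AF]{AF} Ayala, David; Francis, John. A parametrized Pontryagin--Thom theorem. Preprint, 2025.

\bibitem[BHRT]{BHRT} Bell, Mark; Hass, Joel; Rubinstein, J.~Hyam; Tillmann, Stephan. Computing trisections of 4-manifolds. Proc. Natl. Acad. Sci. USA 115 (2018), 10901--10907.

\bibitem[BCGM]{BCGM} Ben Aribi, Fathi; Courte, Sylvain; Golla, Marco; Moussard, Delphine. Multisections of higher-dimensional manifolds. Preprint, 2023.

\bibitem[BRS]{BRS} Buoncristiano, Sandro; Rourke, Colin; Sanderson, Brian. A geometric approach to homology theory. London Math. Soc. Lecture Note Ser. 18, Cambridge University Press, 1976.

\bibitem[CH]{CH} Cavicchioli, Alberto; Hegenbarth, Friedrich. On the determination of PL manifolds by handles of lower dimension. Topology Appl. 53 (1993), 111--118.

\bibitem[Co]{Co} Cohen, Marshall. Simplicial structures and transverse cellularity. Ann. of Math. 85 (1967), 218--245.

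\bibitem[GK]{GK} Gay, David; Kirby, Robion. Trisecting 4-manifolds. Geom. Topol. 20 (2016), 3097--3132.

\bibitem[HT]{HT} Hatcher, Allen; Thurston, William. A presentation for the mapping class group of a closed orientable surface. Topology 19 (1980), 221--237.

\bibitem[HM]{HM} Hirsch, Morris; Mazur, Barry. Smoothings of piecewise linear manifolds. Ann. of Math. Stud. 80, Princeton University Press, 1974.

\bibitem[IK]{IK} Islambouli, Gabriel; Klug, Michael. Representing smooth 4-manifolds as loops in the pants complex. Math. Res. Lett. 28 (2021).

\bibitem[KT]{KT} Kirby, Robion; Thompson, Abigail. A new invariant of 4-manifolds. Proc. Natl. Acad. Sci. USA 115 (2018), 10857--10860.

\bibitem[LP]{LP} Laudenbach, Fran\c{c}ois; Po\'enaru, Valentin. A note on 4-dimensional handlebodies. Bull. Soc. Math. France 100 (1972), 337--344.

\bibitem[MZ]{MZ} Meier, Jeffrey; Zupan, Alexander. Bridge trisections of knotted surfaces in 4-manifolds. Proc. Natl. Acad. Sci. USA 115 (2018), 10880--10886.

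\bibitem[Mo]{Mo} Moussard, Delphine. Multisections of surface bundles and bundles over $S^1$. Preprint, 2023.

\bibitem[Qu]{Qu} Quinn, Frank. Assembly maps in bordism-type theories. Novikov conjectures, index theorems and rigidity, Vol.~1, 201--271. London Math. Soc. Lecture Note Ser. 226, Cambridge University Press, 1995.

\bibitem[RS]{RS} Rourke, Colin; Sanderson, Brian. Introduction to piecewise-linear topology. Springer-Verlag, 1972.

\bibitem[RT]{RT} Rubinstein, J.~Hyam; Tillmann, Stephan. Multisections of piecewise linear manifolds. Indiana Univ. Math. J. 69 (2020).

\end{thebibliography}

\end{document}
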